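\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{defn}[subsection]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
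\newcommand{\SU}{\mathrm{SU}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Fss}{\mathrm{F\mbox{-}ss}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\WD}{WD}

\title[Frobenius semisimplicity over CM fields]{Frobenius semisimplicity for some rank three Galois representations over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a conjugate self-dual cuspidal automorphic representation of $\GL_3$ over a CM field $F$, regular algebraic of weight $0$. We prove that the $l$-adic Galois representations attached to $\pi$ satisfy local--global compatibility without Frobenius semisimplification at every finite place that is not split over $F^+$, unless the local component of $\pi$ lies in one explicit family. There is no restriction on $l$ or on the ramification of $F$ and $\pi$.
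\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\footnotesize
\tableofcontents
}

\section{Introduction}
Let $F$ be a CM field, and let $r_\iota(\pi)$ be the $l$-adic Galois representation attached to a regular algebraic cuspidal automorphic representation $\pi$ of $\GL_n(\A_F)$ and an isomorphism $\iota:\Qbar_l\to\C$. One expects the Weil--Deligne representation of $r_\iota(\pi)$ at a finite place $w$ to be determined by $\pi_w$. Three things have to be identified: its semisimplification, its monodromy operator, and the unipotent part of Frobenius, which should be trivial. For polarizable $\pi$ the first two are known, by work culminating in \cite{Ca1,Ca2}. Without polarizability, the semisimplification was found by Varma \cite{Va} for $w\nmid l$ and by A'Campo--Hevesi--Thorne--Whitmore \cite{AHTW} for $w|l$. The monodromy operator was found in many cases by Allen--Newton \cite{AN} and then by Matsumoto \cite{Mat}.

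None of these results says anything about the unipotent part of Frobenius. When $r_\iota(\pi)$ comes from a variety with good reduction, its triviality is a case of the semisimplicity conjecture of Grothendieck and Serre. Tate's theorem \cite{Ta} gives it for representations that come from abelian varieties, and this is how Coleman--Edixhoven \cite{CE} treated modular forms of weight two. We prove it for a class of representations that in general do not come from abelian varieties:

\begin{theorem}\label{thm:main}
Let $F$ be a CM field and let $\pi$ be a conjugate self-dual, regular algebraic, cuspidal automorphic representation of $\GL_3(\A_F)$ of weight $0$. Let $v$ be a finite place of $F^+$ with a unique place $w$ of $F$ above it, and let $\eta$ be the quadratic character of $(F_v^+)^\times$ attached to $F_w$. Assume that $\rec_{F_w}(\pi_w)$ is not a sum of characters $\chi\oplus\chi\oplus\chi'$ with $\chi|_{(F_v^+)^\times}=\eta$. Then for every prime $l$ and every $\iota:\Qbar_l\xrightarrow{\sim}\C$, the representation $\WD(r_\iota(\pi)|_{G_{F_w}})$ is Frobenius semisimple, and
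\[
\iota\WD(r_\iota(\pi)|_{G_{F_w}})\cong\rec_{F_w}(\pi_w\lvert\det\rvert^{-1}).
\]
\end{theorem}

The case $w|l$ is included. If $\pi_w$ is unramified, the hypothesis fails only when $v$ is inert and $-1$ is a repeated Satake parameter. If the Zariski closure of the image of $r_\iota(\pi)$ contains $\SL_3$, then its Lie algebra has $\pm2$ among its Hodge--Tate weights, so $r_\iota(\pi)$ is not in the tensor category generated by Tate modules of abelian varieties.

When all the Frobenius eigenvalues coincide, the theorem determines the local Galois representation:

\begin{cor}\label{cor:scalar}
Let $F$, $\pi$, $v$ and $w$ be as above, and suppose that $\pi_w$ is unramified with Satake parameters $\{1,1,1\}$.
\begin{enumerate}
\item If $w\nmid l$, then $G_{F_w}$ acts on $r_\iota(\pi)$ by the scalar character $\epsilon_l^{-1}$.
\item If $F_v^+=\Q_l$ and $v$ is inert, then $r_\iota(\pi)|_{G_{F_w}}$ is a direct sum of three crystalline characters, with labelled Hodge--Tate weights $(0,2)$, $(1,1)$ and $(2,0)$.
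\end{enumerate}
\end{cor}

\subsection*{Method of proof}
There are two Jordan types to exclude. A block of size two is incompatible with the sign of the polarization of $r_\iota(\pi)$, except in the case left out of Theorem~\ref{thm:main}. The work lies in excluding a block of size three. After a twist and a quadratic base change, this follows from a statement about the cohomology of compact Picard modular surfaces at non-split places, Theorem~\ref{thm:surface} below.

The Hecke polynomial of such a surface is cubic, so the congruence relation permits a block of size three. At the generic point of the special fibre, however, Frobenius satisfies a relation of degree two over the Hecke algebra. The correspondence measuring the failure of this relation is supported over a curve, and so it kills the orthogonal complement in $H^2$ of the divisor classes. This complement is a direct summand, because numerical and homological equivalence agree for divisors. On it the Jordan blocks have size at most two, and on the divisor classes a power of Frobenius is scalar.

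Several ingredients are familiar. The action of correspondences on transcendental cohomology through the generic point is due to Bloch and Bloch--Srinivas \cite{BS}; see also \cite{KMP}. For unramified groups, the congruence relation on the $\mu$-ordinary locus is due to B\"ultel--Wedhorn \cite{BW} and Moonen \cite{Mo}, and the full relation for $\mathrm{GU}(2,1)$ at an inert prime is due to Koskivirta \cite{Kos}. Since we allow ramification, we prove directly the weak form that we need. Our integral model is a variant of those in \cite{HT,RSZ}. The classes of supersingular cycles were studied by Tian--Xiao \cite{TX} and Xiao--Zhu \cite{XZ}, who show in many cases that they span the Tate classes if the Satake parameter is sufficiently general. Our question only arises for parameters outside that range.

The result falls well short of the expected semisimplicity in general, and each restriction is needed in the argument. At a split place the relation on the ordinary locus is already cubic. In higher rank or weight, the cycles that intervene have codimension greater than one, and numerical and homological equivalence are not known to agree. For non-polarizable representations, such as those of \cite{AN}, no variety is available at all. We prove nothing in these cases, or in the case excluded in Theorem~\ref{thm:main}.

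\subsection*{Notation}
CM fields are totally imaginary. We write $F^+$ for the maximal totally real subfield of $F$ and $c$ for complex conjugation. Weight $0$ means that $\pi_\infty$ has the infinitesimal character of the trivial representation. The local Langlands correspondence $\rec$ is that of \cite{HT}, and we use it to identify characters of a Weil group $W_K$ with characters of $K^\times$. The cyclotomic character $\epsilon_l$ has Hodge--Tate weight $-1$.

For an automorphism $g$ of a finite-dimensional vector space in characteristic zero, let $\nu(g)$ be the logarithm of its unipotent part. Thus $\nu(g^m)=m\nu(g)$, and $\nu(g)^2=0$ if and only if all Jordan blocks of $g$ have size at most two. For a Weil--Deligne representation $D$, let $\nu_D$ be $\nu$ of a Frobenius lift. It does not depend on the lift, and it commutes with the Weil group and with the monodromy operator \cite[\S8]{De}. The representation $D$ is Frobenius semisimple if and only if $\nu_D=0$. The Jordan type of $\nu_D$ is unchanged by twisting and by restriction to a finite extension.

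If $l$ is the residue characteristic, $\WD$ denotes Fontaine's functor on de Rham representations. For every $l$, it is an exact tensor functor that commutes with restriction.

\section{Correspondences on surfaces}\label{sec:corr}
Let $k=\overline{\F}_p$ and let $X$ be a smooth projective connected surface over $k$. In this section $H^2(X)$ denotes either \'etale cohomology with coefficients in $\Qbar_l$, where $l\neq p$, or crystalline cohomology with scalars extended to an algebraic closure of $W(k)[1/p]$. We ignore Tate twists. A \emph{correspondence} is an element $Z$ of $\CH^2(X\times X)_\Q$. It acts on cohomology and on Chow groups by $Z_*(y)=p_{2*}(Z\cdot p_1^*y)$.

Let $H^2_\alg\subset H^2(X)$ be the span of the classes of divisors, and let $H^2_\tr$ be its orthogonal complement for the cup product.

\begin{lemma}\label{lem:split}
We have $H^2(X)=H^2_\alg\oplus H^2_\tr$, and every correspondence preserves both summands.
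\end{lemma}

\begin{proof}
A numerically trivial divisor has a nonzero multiple that is algebraically equivalent to zero \cite{Mats}, so its cohomology class vanishes. Hence $H^2_\alg$ is spanned by the classes of divisors that form a $\Q$-basis modulo numerical equivalence. Their intersection matrix is invertible, which gives the decomposition. A correspondence and its transpose both preserve $H^2_\alg$, so both preserve $H^2_\tr$.
\end{proof}

Let $\Omega$ be an algebraic closure of $k(X)$, and let $\cG\subset X(\Omega)$ be the set of points lying over the generic point of $X$. These are the $k$-embeddings $k(X)\to\Omega$. Since $\Omega$ is algebraic over the image of each of them, $\cG$ is a single orbit of $\Aut(\Omega/k)$. The next lemma is the argument of \cite{BS}.

\begin{lemma}\label{lem:generic}
Let $Z$ be a correspondence and let $x\in\cG$. If $Z_*[x]=0$ in $\CH_0(X_\Omega)_\Q$, then $Z_*$ kills $H^2_\tr$.
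\end{lemma}

\begin{proof}
The class $Z_*[x]$ is the base change along $x$ of the restriction of $Z$ to the generic fibre of $p_1$. The map $\CH_0(X_{k(X)})_\Q\to\CH_0(X_\Omega)_\Q$ is injective, so this restriction is zero. By the localization sequence, $Z$ is then a linear combination of irreducible surfaces $Z'$ with $p_1(Z')\neq X$.

Let $\widetilde{Z}'$ be a resolution of such a surface. Its first projection to $X$ factors through a point or through the normalization $\widetilde{C}$ of a curve $C\subset X$. A class $y\in H^2_\tr$ pulls back to zero on $\widetilde{C}$, since the trace of the pullback is $y\cdot[C]=0$. So $y$ pulls back to zero on $\widetilde{Z}'$, and $Z'_*y=0$.
\end{proof}

\begin{prop}\label{prop:criterion}
Let $\Fr:X\to X$ be the Frobenius endomorphism attached to a model of $X$ over a finite field. Suppose we are given a bijection $U:\cG\to\cG$ commuting with $\Aut(\Omega/k)$, and a correspondence $Z$, such that:
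\begin{enumerate}
\item $\Fr=U^m$ on $\cG$ for some $m\in\Z$.
\item $Z_*$ is a semisimple endomorphism of $H^2(X)$.
\item For some $x\in\cG$ we have $Z_*[x]=a_1[Ux]+a_0[x]+a_{-1}[U^{-1}x]$, with $a_i\in\Q$ and $(a_1,a_{-1})\neq(0,0)$.
\end{enumerate}
Then $\nu(\Fr^*)^2=0$ on $H^2(X)$.
\end{prop}

\begin{proof}
The point $Ux$ is fixed by the stabilizer of $x$. It therefore lies over a closed point of $X_{k(X)}$ whose residue field is purely inseparable over $k(X)$. Let $Z_U$ be the closure of this point in $X\times X$, divided by its degree. Then $Z_{U*}[x]=[Ux]$, and by conjugation the same formula holds for every point of $\cG$. Define $Z_{U^{-1}}$ in the same way.

Let $u$ be the action of $Z_U$ on $H^2_\tr$. By Lemma~\ref{lem:generic}, $Z_{U^{-1}}$ acts as an inverse of $u$, and we have
\[
\Fr_*=u^m,\qquad Z_*=a_1u+a_0+a_{-1}u^{-1}\qquad\text{on }H^2_\tr.
\]
By (2), $H^2_\tr$ is the direct sum of the eigenspaces of $Z_*$, and these are stable under $u$. On the eigenspace for $t$, the operator $u$ satisfies the nontrivial equation
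\[
a_1u^2+(a_0-t)u+a_{-1}=0.
\]
Hence $\nu(u)^2=0$. Since $\Fr_*\Fr^*$ is a nonzero scalar, $\nu(\Fr^*)^2=0$ on $H^2_\tr$.

Finally, $H^2_\alg$ is spanned by finitely many divisors, all defined over one finite field. So a power of $\Fr^*$ is scalar on it, and we conclude by Lemma~\ref{lem:split}.
\end{proof}

\section{Picard modular surfaces}\label{sec:picard}
Throughout this section we fix the following data:
\begin{itemize}
\item a CM field $F$ with $F^+\neq\Q$, and a prime $p$;
\item a place $v|p$ of $F^+$ that is inert in $F$, with $w$ the place above it, such that all other places of $F^+$ above $p$ split in $F$;
\item a real embedding $\tau$ of $F^+$, and an identification $\C=\Qbar_p$ under which $\tau$ induces $v$;
\item a hermitian space $(V,h)$ of dimension three over $F$, of signature $(2,1)$ at $\tau$ and definite at the other real places, and a self-dual $\cO_{F_w}$-lattice $\Lambda_w\subset V_w$.
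\end{itemize}
We allow $p=2$, and $F^+$ may be ramified at $p$. Let $e$ and $f$ be the ramification index and residue degree of $v$ over $p$, and put $d=ef$. Fix $\varpi\in\cO_{F^+}$ that is a uniformizer at $v$.

Let $\B$ be the space of negative lines in $V\otimes_{F^+,\tau}\R$, with either of its two invariant complex structures.

\begin{theorem}\label{thm:surface}
Let $L=L^vL_v\subset\UU(V)(\A_{F^+}^\infty)$ be a neat compact open subgroup, with $L_v$ the stabilizer of $\Lambda_w$, and let $\Gamma=\UU(V)(F^+)\cap L$. Let $S_\Gamma$ be a model of the projective surface $\Gamma\backslash\B$ over a finite extension $K$ of $\Q_p$. Then for every prime $l$, the Weil--Deligne representation $D$ of $H^2_{\text{\'et}}(S_{\Gamma,\overline{K}},\Qbar_l)$ satisfies $\nu_D^2=0$.
\end{theorem}

The proof takes up the rest of the section. We may enlarge $K$, and we may shrink $\Gamma$, since pullback along a finite covering is injective on cohomology. Let $\cO$ be the ring of integers of $K$. We assume that $K$ contains all conjugates of $F$, and we let $k=\overline{\F}_p$ be the residue field of $\Qbar_p$.

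\subsection{An integral model}
Let $\varphi_0:F\to\C$ extend $\tau$, and let $\kappa_0:\cO_F\to k$ be its reduction. Complex conjugation acts without fixed points on the set of ring homomorphisms $\kappa:\cO_F\to k$. Choose a set $\Sigma$ containing one place of $F$ above each $p$-adic place of $F^+$ other than $v$. Then choose a set $\Psi$ of representatives for the pairs $\{\kappa,\kappa c\}$ that contains $\kappa_0$ and every $\kappa$ with kernel in $\Sigma$. The embeddings $F\to\C$ with reduction in $\Psi$ form a CM type $\Phi$.

For $z\in\B$, let $J_z$ be the complex structure on
\[
V\otimes_\Q\R=\bigoplus_{\varphi\in\Phi}V\otimes_{F,\varphi}\C
\]
that is $i$ on the line $z\subset V\otimes_{F,\varphi_0}\C$ and $-i$ on its orthogonal complement. For one of the two choices of $\varphi_0$, these Hodge structures vary holomorphically for our complex structure on $\B$. We make that choice.

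By weak approximation there is $\delta\in F$ with $\delta^c=-\delta$ such that the alternating form $\mathrm{Tr}_{F/\Q}(\delta h)$ polarizes the $J_z$ and is perfect on $\Lambda_w$. Choose an $\cO_F$-lattice $\Lambda\subset V$, with completion $\Lambda_w$ at $w$, on which this form is integral. Let $\gn$ be the product of an integer $N\geq3$ prime to $p$ and of powers of the primes in $\Sigma$, and put
\[
\Gamma(\gn)=\{\gamma\in\UU(V)(F^+):\gamma\Lambda=\Lambda,\ \gamma\equiv1\bmod\gn\}.
\]
At the place below $u\in\Sigma$ the unitary group is $\GL(V_u)$. So $\Gamma(\gn)\subset\Gamma$ for sufficiently divisible $\gn$, and we may assume that $\Gamma=\Gamma(\gn)$.

The ring $\cO_F\otimes_\Z\cO$ is a product of local rings indexed by the $\kappa$, and we write $H=\bigoplus_\kappa H_\kappa$ for the resulting decomposition of a module. Let $\cM$ be the functor on $\cO$-schemes classifying triples $(A,\lambda,\beta)$, where:
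\begin{itemize}
\item $A$ is an abelian scheme of dimension $3[F^+:\Q]$ with an action of $\cO_F$, such that $(\Lie A)_\kappa=0$ for $\kappa\in\Psi-\{\kappa_0\}$, and $(\Lie A)_{\kappa_0}$ is a line bundle on which $\cO_F$ acts through $\varphi_0$;
\item $\lambda$ is a polarization of degree $[\Lambda^\vee:\Lambda]$ that induces $c$ on $\cO_F$ and is principal on $A[w^\infty]$;
\item $\beta:\gn^{-1}\Lambda/\Lambda\to A[\gn]$ is an $\cO_F$-linear isomorphism.
\end{itemize}
For $u\in\Sigma$, the group $A[u^\infty]$ is \'etale, and $A[(u^c)^\infty]$ is of multiplicative type because it is isogenous to the dual of $A[u^\infty]$. In particular $A[\gn]$ is \'etale. As in \cite[\S5]{Kot}, $\cM$ is represented by a quasi-projective $\cO$-scheme. The abelian varieties $(V\otimes\R,J_z)/\Lambda$ identify $\Gamma\backslash\B$ with a connected component of $\cM(\C)$.

\begin{lemma}\label{lem:model}
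The scheme $\cM$ is smooth and projective over $\cO$, of relative dimension two.
\end{lemma}

\begin{proof}
We check the valuative criterion. After extending the discrete valuation ring, we may assume that $A$ has semistable reduction. The part of the Lie algebra of its N\'eron model indexed by $\Psi$ has rank one. If the toric part of the reduction were nonzero, its cocharacter group would be a nonzero projective $\cO_F$-module. It would then contribute a subspace of dimension at least $\#\Phi=[F^+:\Q]>1$ to this part. So $A$ has good reduction, and all the structures extend. This proves properness.

It is now enough to prove smoothness at the points of $\cM(k)$. At such a point the Dieudonn\'e module of $A$ is free of rank three over $\cO_F\otimes W(k)$. Indeed it is torsion free, and elements of $\cO_F$ have rational characteristic polynomials on it. By Nakayama's lemma and a count of ranks, the de Rham homology of a deformation to an Artinian local $\cO$-algebra $R$ is free of rank three over $\cO_F\otimes R$. The same holds for the value $H$ of its crystal on a square-zero thickening $R'\to R$.

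By Grothendieck--Messing theory \cite{Me}, lifts of $(A,\lambda)$ with the $\cO_F$-action correspond to isotropic $\cO_F$-stable lifts to $H$ of the Hodge filtration. The level structure lifts uniquely. For $\kappa\neq\kappa_0,\kappa_0c$, the filtration on $H_\kappa$ is zero or everything. The filtration on $H_{\kappa_0c}$ must be the annihilator of the one on $H_{\kappa_0}$. The latter amounts to a rank one quotient of the free rank three $R'$-module $H\otimes_{\cO_F\otimes R',\varphi_0}R'$. So the lifting problem is that of a point of $\mathbf{P}^2$.
\end{proof}

After enlarging $K$, there is a connected component $\cS$ of $\cM$ with generic fibre $S_\Gamma$. Put $X=\cS_k$. This is a smooth projective connected surface, and we use the notation $\Omega$ and $\cG$ of \S\ref{sec:corr} for it.

\subsection{Ordinary points}
Let $x=(A,\lambda,\beta)\in\cM(\Omega)$, and let $M$ be the covariant Dieudonn\'e module of $A[w^\infty]$, with Verschiebung $\sV$. Thus $M/\sV M$ is the Lie algebra. We have $M=\bigoplus_{i\in\Z/2f\Z}M_i$, where $M_0$ corresponds to $\kappa_0$, $M_f$ corresponds to $\kappa_0c$, and $\sV M_{i+1}\subset M_i$. Each $M_i$ is free of rank three over a discrete valuation ring with uniformizer $\varpi$. The polarization gives a perfect pairing on $M$, which pairs $M_i$ with $M_{i+f}$. The condition on $\Lie A$ and this duality show the following:
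\begin{itemize}
\item For half of the $i\neq0,f$ we have $\sV M_{i+1}=M_i$, and for the other half we have $\sV M_{i+1}=pM_i$.
\item $M_0/\sV M_1$ and $\sV M_{f+1}/pM_f$ both have length one.
\end{itemize}
Define $\sV':M\to M$ by dividing $\sV:M_{i+1}\to M_i$ by $\varpi^e$ when its image is $pM_i$, and by $\varpi^{e-1}$ when $i=f$. Then
\begin{equation}\label{eq:coker}
M_i/\sV'M_{i+1}\text{ is killed by }\varpi\text{ and has length }
\begin{cases}1&i=0,\\2&i=f,\\0&\text{otherwise,}\end{cases}
\end{equation}
and $\sV^{2f}=\varpi^{d-1}(\sV')^{2f}$.

Let $s_0\leq s_1\leq s_2$ be the slopes of $(\sV')^{2f}$ on $M_0$, for the valuation taking the value $1$ on $\varpi$. They are nonnegative, and the slopes of $A[w^\infty]$ are the numbers $(d-1+s_j)/2d$. The polarization gives $s_1=1$ and $s_0+s_2=2$.

\begin{defn}
We call $x$ \emph{ordinary} if $(s_0,s_1,s_2)=(0,1,2)$. Equivalently, the smallest slope of $A[w^\infty]$ takes its least possible value $(d-1)/2d$.
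\end{defn}

\begin{lemma}\label{lem:dense}
Every point of $\cG$ is ordinary.
\end{lemma}

\begin{proof}
The smallest slope cannot decrease under specialization, and $X$ is irreducible. So it is enough to find one ordinary point of $X$. We will reduce a CM point.

By weak approximation, choose a vector of $V$ that is positive at $\tau$, lies in $\Lambda_w$, and has norm a unit at $v$. Its orthogonal complement $V'$ has signature $(1,1)$ at $\tau$ and is a hyperbolic plane at $v$. Applying weak approximation again, choose a self-adjoint endomorphism $\xi$ of $V'$ whose eigenvalues are real and distinct at every real place, and lie in $F_w-F_v^+$ at $v$. These conditions are open. They are also nonempty: at $v$ one can take $\mathrm{diag}(a,a^c)$ in a hyperbolic basis.

The field $F^+[\xi]$ is then a totally real quadratic extension of $F^+$, with completion $F_w$ at $v$. Hence $w$ splits in the CM field $E=F[\xi]$ into two places $w'$ and $w''$, which are exchanged by $c$.

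Let $z\in\B$ be the negative eigenline of $\xi$ at $\tau$. The corresponding abelian variety has an isogeny factor with homology $V'$ and complex multiplication by $E$. Let $\varphi'$ and $\varphi''$ be the extensions of $\varphi_0$ to $E$, where $E$ acts on $z$ through $\varphi'$. The CM type of this factor consists of $\varphi'$, $\varphi''c$, and both extensions of $\varphi c$ for each $\varphi\in\Phi-\{\varphi_0\}$.

Say that $\varphi'$ induces $w'$. Then $\varphi''$ induces $w''$, so $\varphi''c$ induces $w'$. Since $d$ elements of $\Phi$ induce $w$, exactly $d-1$ of the $2d$ embeddings inducing $w''$ belong to the CM type. By the Shimura--Taniyama formula, the $w''$-divisible group of the reduction has slope $(d-1)/2d$. The reduction is a point of $X$ because $\cS$ is proper.
\end{proof}

\begin{lemma}\label{lem:slopes}
Let $x$ be ordinary. For $s\in\{0,1,2\}$, let $M^s$ be the intersection of $M$ with the part of $M[1/p]$ on which $(\sV')^{2f}$ has slope $s$. Then $M=M^0\oplus M^1\oplus M^2$. Each $M^s_i$ has rank one, and
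\[
\sV'M^s_{i+1}=\varpi^{n(s,i)}M^s_i
\]
for integers $n(s,i)$ that do not depend on $x$.
\end{lemma}

\begin{proof}
Fitting's lemma for $(\sV')^{2f}$ shows that the projector onto the part of slope $0$ preserves $M$. Its adjoint for the perfect pairing is the projector onto the part of slope $2$, which therefore also preserves $M$. This gives the decomposition.

By \eqref{eq:coker}, we have $n(s,i)=0$ for $i\neq0,f$, while $n(s,0)$ and $n(s,f)$ lie in $\{0,1\}$ and have sum $s$. This determines them for $s=0$ and $s=2$. Since $\sum_sn(s,0)=1$, they are also determined for $s=1$.
\end{proof}

A \emph{$w$-isogeny} between two points of $\cM$, with values in any scheme, will mean an $\cO_F$-linear quasi-isogeny $\psi:A\to A'$ with the following properties:
\begin{itemize}
\item $b\psi$ and $b\psi^{-1}$ are homomorphisms, for some generator $b\in\cO_{F^+}$ of a power of the prime $v$. Thus $\psi$ is an isomorphism on divisible groups away from $w$.
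\item $\psi^*\lambda'=\lambda$ and $\psi\circ\beta=\beta'$.
\end{itemize}

Let $x\in\cM(\Omega)$ be ordinary and let $j\in\Z$. The lattice
\[
M(j)=\varpi^jM^0\oplus M^1\oplus\varpi^{-j}M^2
\]
is self-dual, and it is isomorphic to $M$ as a Dieudonn\'e module with $\cO_F$-action. So there is a $w$-isogeny from $x$ to a unique ordinary point $U^jx\in\cM(\Omega)$ that identifies the Dieudonn\'e module of $U^jx$ at $w$ with $M(j)$. This defines an action of $\Z$ on the ordinary points of $\cM(\Omega)$. By transport of structure, it commutes with $\Aut(\Omega/k)$.

\begin{lemma}\label{lem:isogenies}
Let $\psi$ be a $w$-isogeny from an ordinary point $x$ to a point $y\in\cM(\Omega)$, and suppose that $\varpi\psi$ and $\varpi\psi^{-1}$ are homomorphisms. Then $y\in\{U^{-1}x,x,Ux\}$.
\end{lemma}

\begin{proof}
The point $y$ is ordinary, and $\psi$ identifies its Dieudonn\'e module at $w$ with a lattice $M'\subset M[1/p]$. By Lemma~\ref{lem:slopes} for $y$, we have $M'=\bigoplus_{s,i}\varpi^{m(s,i)}M^s_i$ for some integers $m(s,i)$. The $n(s,i)$ are the same for $M$ and $M'$, so $m(s,i)=m(s)$ is independent of $i$. Since $M'$ is self-dual, $m(1)=0$ and $m(2)=-m(0)$. Thus $M'=M(j)$ for some $j$. Finally $\varpi M\subset M'\subset\varpi^{-1}M$ gives $|j|\leq1$.
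\end{proof}

\begin{lemma}\label{lem:frob}
There is an integer $m\geq1$ such that $\F_{p^{2fm}}$ contains the residue field of $\cO$, and such that the $p^{2fm}$-power Frobenius endomorphism $\Fr$ of $\cM_k$ agrees with $U^m$ on ordinary points.
\end{lemma}

\begin{proof}
Write $\gp_u$ for the prime ideal of a place $u$ of $F$ and $e_u$ for its ramification index. The ideal
\[
\ga=\gp_w^d\prod_{u\in\Sigma}\gp_{u^c}^{2fe_u}
\]
is prime to $\gn$ and satisfies $\ga\ga^c=(p^{2f})$. If $\ga^t=(a)$, then $p^{2ft}a/a^c$ generates $\ga^{2t}$ and has norm $p^{4ft}$ to $F^+$. Taking a power of this element, we find a sufficiently divisible $m$ and a generator $\alpha$ of $\ga^m$ with $\alpha\alpha^c=p^n$ and $\alpha\equiv1\bmod\gn$, where $n=2fm$.

Let $x=(A,\lambda,\beta)$ be ordinary, and let $\psi:A\to A^{(p^n)}$ be the composite of $\alpha^{-1}$ with the relative Frobenius. The two conditions on $\alpha$ show that $\psi$ respects the polarizations and the level structures. It identifies the Dieudonn\'e module of $A^{(p^n)}$ with the image of that of $A$ under $\alpha\sV^{-n}$.

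At $u\in\Sigma$, the operator $\sV$ is bijective and $\alpha$ is a unit. At $u^c$, the operator $\sV/p$ is bijective and $\alpha/p^n$ is a unit. So $\psi$ is a $w$-isogeny. At $w$ we have
\[
\alpha\sV^{-n}M^s=\varpi^{md-m(d-1+s)}M^s=\varpi^{m(1-s)}M^s.
\]
Hence $\alpha\sV^{-n}M=M(m)$, which says that $\Fr(x)=U^mx$.
\end{proof}

\subsection{The Hecke correspondence}
Call two distinct self-dual lattices $\Lambda',\Lambda''\subset V_w$ \emph{neighbours} if $\varpi\Lambda'\subset\Lambda''\subset\varpi^{-1}\Lambda'$. The self-dual lattices are the hyperspecial vertices of the Bruhat--Tits tree of $\SU(V)(F_v^+)$, and neighbours are those at distance two. So this relation defines a connected graph, on whose vertices $\SU(V)(F_v^+)$ acts transitively. Let $\cN$ be the finite set of neighbours of $\Lambda_w$.

Let $\Delta$ be the group of elements of $\SU(V)(F^+)$ that preserve $\Lambda$ away from $w$ and are congruent to $1$ modulo $\gn$. The group $\SU(V)$ is isotropic at both $\tau$ and $v$. By strong approximation, $\Delta$ is therefore dense in $\SU(V)(F_v^+)$, and also dense in $\SU(V)(F^+_\tau)=\SU(2,1)$.

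Put $Y=\Gamma\backslash(\B\times\cN)$. It classifies a point of $S_\Gamma$ together with a neighbour of its $w$-adic Tate module. The projection $p_1:Y\to S_\Gamma$ is finite \'etale of degree $\#\cN$. Changing the lattice gives a second map $p_2:Y\to\cM_\C$ and a $w$-isogeny $\psi$ from $p_1$ to $p_2$, for which $\varpi\psi$ and $\varpi\psi^{-1}$ are homomorphisms.

Every element of $\cN$ has the form $\gamma\Lambda_w$ with $\gamma\in\Delta$, and $p_2(z,\gamma\Lambda_w)$ is the class of $\gamma^{-1}z$. So $p_2$ is also a finite \'etale map to $S_\Gamma$. Let $T=(p_1,p_2)_*[Y]$. This cycle equals its transpose, since being neighbours is symmetric. After enlarging $K$, all of these objects are defined over $K$.

\begin{lemma}\label{lem:hecke}
The operator $T_*$ on $H^2(\Gamma\backslash\B,\C)$ is semisimple, and its eigenspace for the eigenvalue $\#\cN$ is spanned by the canonical class.
\end{lemma}

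\begin{proof}
The maps $p_1$ and $p_2$ are local isometries. So $T_*$ preserves harmonic forms and is self-adjoint for the $L^2$ inner product, which proves the first claim. If $\omega$ is harmonic and $T_*\omega=\#\cN\cdot\omega$, then
\[
\|p_1^*\omega-p_2^*\omega\|^2=2\,\#\cN\,\|\omega\|^2-2\langle T_*\omega,\omega\rangle=0.
\]
So the pullback of $\omega$ to $\B$ is fixed by every $\gamma\in\Delta$ with $\gamma\Lambda_w\in\cN$, as well as by $\Delta\cap\Gamma$. These elements generate $\Delta$, because the graph is connected. By density the pullback is invariant under $\SU(2,1)$. It is therefore a multiple of the K\"ahler form, whose class is proportional to the canonical class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
Let $H^2(X)$ be \'etale cohomology if $l\neq p$, and crystalline cohomology if $l=p$. By smooth and proper base change, or by the crystalline comparison theorem \cite{Fa}, it suffices to prove that $\nu(\Fr^*)^2=0$ on $H^2(X)$, with $\Fr$ as in Lemma~\ref{lem:frob}.

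Let $Z$ be the specialization of $T$, that is, the special fibre of its closure in $\cS\times_\cO\cS$. It is an effective cycle on $X\times X$ with $p_{1*}Z=\#\cN\cdot[X]$. The comparison of $H^2(X)$ with the \'etale or de Rham cohomology of $S_\Gamma$ is compatible with specialization of cycles; see \cite[\S20.3]{Fu}, and \cite{BO,GM} in the crystalline case. So Lemma~\ref{lem:hecke} shows that $Z_*$ is semisimple on $H^2(X)$, and that its eigenspace for $\#\cN$ lies in $H^2_\alg$.

Let $\cY$ be the normalization of $\cS\times_\cO\cS$ in $Y$. It is finite over $\cS\times_\cO\cS$, and its image contains the support of $Z$. Homomorphisms of abelian schemes over a normal base extend from a dense open subset \cite[Proposition~I.2.7]{FC}. Hence $\psi$ extends to a $w$-isogeny over $\cY$, and $\varpi\psi^{\pm1}$ are still homomorphisms. Now fix $x\in\cG$. By Lemmas~\ref{lem:dense} and~\ref{lem:isogenies}, the fibre of $Z$ over $x$ is a cycle
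\[
a_1[Ux]+a_0[x]+a_{-1}[U^{-1}x],\qquad a_i\geq0,\quad a_1+a_0+a_{-1}=\#\cN,
\]
in which a coefficient is zero if the corresponding point does not lie on $X$.

Suppose that $a_1=a_{-1}=0$. Then Lemma~\ref{lem:generic} shows that $Z_*=\#\cN$ on $H^2_\tr$. Hence $H^2_\tr=0$, and a power of $\Fr^*$ is scalar on $H^2(X)$.

Otherwise one of $U^{\pm1}x$ lies on $X$. It has the same stabilizer in $\Aut(\Omega/k)$ as $x$, so its field of definition has the same perfect closure as that of $x$. It therefore belongs to $\cG$. As $\cG$ is a single orbit, $U$ restricts to a bijection of $\cG$. Together with Lemma~\ref{lem:frob}, this verifies all the hypotheses of Proposition~\ref{prop:criterion}.
\end{proof}

\section{Local--global compatibility}
In this section $F$ is any CM field, and $\pi$ is a conjugate self-dual, regular algebraic, cuspidal automorphic representation of $\GL_3(\A_F)$ of weight $0$. Fix $l$ and $\iota$, and put $\rho=r_\iota(\pi)\otimes\epsilon_l$. We use the following known results.

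\begin{theorem}\label{thm:known}
The semisimple representation $\rho$ has these properties.
\begin{enumerate}
\item It is de Rham above $l$, with all labelled Hodge--Tate weights equal to $\{-1,0,1\}$. For every finite place $w$ we have $\iota\WD(\rho|_{G_{F_w}})^{\Fss}\cong\rec_{F_w}(\pi_w)$.
\item For a complex conjugation $c\in G_{F^+}$, there is a nondegenerate symmetric form on $\rho$ with $\langle\rho(\sigma)x,\rho(c\sigma c)y\rangle=\langle x,y\rangle$ for all $\sigma\in G_F$.
\item Suppose that $F^+\neq\Q$, that $\rho$ is irreducible, and that $\pi$ is unramified at a place $w$ lying over an inert place $v$. Let $V$ be a hermitian space of signature $(2,1)$ at one real place and $(3,0)$ at the others, with a self-dual lattice $\Lambda_w\subset V_w$. Then there is a neat level $L=L^vL_v$, with $L_v$ the stabilizer of $\Lambda_w$, such that $r_\iota(\pi)$ or $r_\iota(\pi)^c$ is a subquotient of $H^2_{\text{\'et}}(\mathrm{Sh}(V,L)_{\overline{F}},\Qbar_l)$. Here $\mathrm{Sh}(V,L)$ is the Shimura surface over $F$ attached to $\UU(V)$.
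\end{enumerate}
\end{theorem}

\begin{proof}
For (1), see \cite[Theorem~2.1.1]{BLGGT} and \cite{Ca1,Ca2}. Part (2) is the theorem of Bella\"iche--Chenevier \cite{BC}, in the form given in \cite[Theorem~2.1.1]{BLGGT}. For (3), Rogawski's classification \cite[Chapters~13 and~14]{Rog90} shows that $\pi$ is the base change of a stable packet on $\UU(V)$. This packet has an automorphic member that is spherical at $v$ and cohomological with trivial coefficients. Its contribution to $H^2$ is computed in \cite{Rog92}; see \cite[\S3.2]{LTXZZ} for the statement for $\UU(V)$.
\end{proof}

Now let $v$, $w$ and $\eta$ be as in Theorem~\ref{thm:main}, but make no assumption on $\pi_w$. Put $D=\WD(\rho|_{G_{F_w}})$.

\begin{lemma}\label{lem:sign}
Suppose that $\nu_D^j$ has rank one for some $j\geq1$. Then $W_{F_w}$ acts on $D/\ker\nu_D^j$ by a character $\chi$ with $\chi|_{(F_v^+)^\times}=\eta^j$.
\end{lemma}

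\begin{proof}
Write $R=\Ind_{G_F}^{G_{F^+}}\rho=\rho\oplus c\rho$. By Theorem~\ref{thm:known}(2), the formula
\[
(x+cx',y+cy')=\langle x,y'\rangle+\langle y,x'\rangle
\]
defines a nondegenerate symmetric $G_{F^+}$-invariant form on $R$, for which both summands are isotropic. So $\WD(R|_{G_{F_v^+}})=D\oplus D'$ is an orthogonal representation of $W_{F_v^+}$, in which $D$ and $D'$ are isotropic and stable under $W_{F_w}$.

Fix $\phi\in W_{F_v^+}-W_{F_w}$. It exchanges $D$ and $D'$, because the operator $(1,-1)$ is a $G_{F_v^+}$-equivariant map from $R$ to $R\otimes\eta$. The operator $\nu$ attached to $\WD(R|_{G_{F_v^+}})$ is skew-adjoint and commutes with $W_{F_v^+}$. Its restriction to $D$ is a nonzero multiple of $\nu_D$.

For $x,y\in D$, put $B(x,y)=(x,\phi^{-1}\nu^jy)$. The left and right kernels of $B$ are both $\ker\nu_D^j$, so $B$ is a nonzero form on the line $D/\ker\nu_D^j$. For $\sigma\in W_{F_w}$ we have
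\[
B(\sigma x,\phi\sigma\phi^{-1}y)=B(x,y),\qquad B(y,x)=(-1)^jB(x,\phi^2y).
\]
Hence $\chi(\sigma\cdot\phi\sigma\phi^{-1})=1$ and $\chi(\phi^2)=(-1)^j$. These identities say that the composite of $\chi$ with the transfer $W_{F_v^+}^{\mathrm{ab}}\to W_{F_w}^{\mathrm{ab}}$ is $\eta^j$. Under class field theory, the transfer is the inclusion $(F_v^+)^\times\subset F_w^\times$.
\end{proof}

\begin{theorem}\label{thm:nothree}
We have $\nu_D^2=0$.
\end{theorem}

\begin{proof}
Assume for a contradiction that $\nu_D$ is a regular nilpotent operator. The elements of $W_{F_w}$ act on $D^{\Fss}$ by semisimple operators commuting with $\nu_D$, so they act by scalars. It follows that the monodromy operator vanishes and that $D^{\Fss}=\chi^{\oplus3}$ for a character $\chi$. By Lemma~\ref{lem:sign} with $j=2$, $\chi$ is trivial on $(F_v^+)^\times$. So $\iota\chi(z)=\mu(z/z^c)$ for a character $\mu$ of $\UU(1)(F_v^+)$.

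The compact group $\UU(1)(F_v^+)\times\UU(1)(F^+\otimes\R)$ embeds in $\UU(1)(F^+)\backslash\UU(1)(\A_{F^+})$. Hence $\mu$ extends to an automorphic character $\widetilde{\mu}$ that is trivial at infinity. Twisting $\pi$ by $z\mapsto\widetilde{\mu}(z/z^c)^{-1}$ preserves its weight and its conjugate self-duality. By Theorem~\ref{thm:known}(1), we may therefore assume that $\pi_w$ is unramified.

Let $p$ be the residue characteristic of $v$. By weak approximation, there is a totally real quadratic extension $F_1^+/F^+$ with the following completions:
\begin{itemize}
\item At a place $v'|p$ that is different from $v$ and not split in $F$, the completion is $F\otimes_{F^+}F^+_{v'}$.
\item At $v$, the completion is a quadratic field $K'\neq F_w$ such that $F_wK'/K'$ is unramified. If $v$ is inert, any ramified quadratic extension will do. If $v$ is ramified, take the third quadratic subextension of the compositum of $F_w$ with the unramified quadratic extension of $F_v^+$.
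\end{itemize}
Put $F_1=FF_1^+$. There is one place of $F_1^+$ above $v$, it is inert in $F_1$, and all the other $p$-adic places split. Since $3$ is odd, the base change of $\pi$ to $F_1$ is cuspidal \cite{AC}. It is conjugate self-dual of weight $0$, and its Galois representation is $r_\iota(\pi)|_{G_{F_1}}$. Replacing $F$ by $F_1$, we may assume that $F$ and $v$ satisfy the hypotheses of \S\ref{sec:picard}.

The representation $\rho$ is semisimple and $D$ is indecomposable, so $\rho$ is irreducible. Choose $a\in F^+$ that is a unit at $v$ and is negative at exactly one real place $\tau$. Apply Theorem~\ref{thm:known}(3) to the hermitian form $\mathrm{diag}(1,1,a)$. Since $w^c=w$, the conjugate of $\rho$ has the same Jordan type at $w$ as $\rho$. So $\nu^2\neq0$ on the Weil--Deligne representation at $w$ of $H^2_{\text{\'et}}(\mathrm{Sh}(V,L)_{\overline{F}},\Qbar_l)$.

Identify $\C$ with $\Qbar_p$ so that $\tau$ induces $v$. Both embeddings of $F$ extending $\tau$ then induce $w$. Over a finite extension of $F_w$, the surface $\mathrm{Sh}(V,L)$ becomes a disjoint union of models of surfaces $\Gamma_g\backslash\B$, where $\Gamma_g=\UU(V)(F^+)\cap gLg^{-1}$. The group $g_vL_vg_v^{-1}$ is the stabilizer of the self-dual lattice $g_v\Lambda_w$. So Theorem~\ref{thm:surface} applies to each of these surfaces and gives $\nu^2=0$, a contradiction.
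\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:known}(1), it is enough to show that $\nu_D=0$. If not, Theorem~\ref{thm:nothree} shows that $\nu_D$ has rank one and square zero. By Lemma~\ref{lem:sign}, $W_{F_w}$ acts on $D/\ker\nu_D$ by a character $\chi$ with $\chi|_{(F_v^+)^\times}=\eta$. It acts by the same character on $\nu_D(D)\subset\ker\nu_D$. So the Weil representation underlying $D^{\Fss}$ is $\chi\oplus\chi\oplus\chi'$ for some $\chi'$.

Both $\chi$ and $\det D$ are conjugate self-dual, so $\chi'$ is too. Such characters are trivial on the cocompact subgroup of $F_w^\times$ formed by the norms to $F_v^+$, so they have finite order. Hence no two of the three characters differ by $|\cdot|$, and the monodromy operator is zero. Thus $\rec_{F_w}(\pi_w)$ has the form that we excluded.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:scalar}]
By Theorem~\ref{thm:main}, $D$ is the trivial Weil--Deligne representation. This proves (1).

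In case (2), $r_\iota(\pi)|_{G_{F_w}}$ is crystalline. Its filtered module is a sum $D_0\oplus D_1$ over the two embeddings of $F_w$. The crystalline Frobenius exchanges the summands, and its square is the scalar $l^2$. Use Frobenius to transport the filtration of $D_1$ to $D_0$. Two filtrations of a vector space are split by a common basis, so the filtered module is a direct sum of three objects of rank one. Each of them is weakly admissible, being a direct summand, so its two labelled weights add up to $2$. The weights at each embedding are $\{0,1,2\}$, which gives the three pairs in the statement.
\end{proof}

\end{document}
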